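\documentclass[sigplan, screen, nonacm]{acmart}
\usepackage{mathtools, enumitem, booktabs, tikz}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\ket}[1]{\left| #1 \right>}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\HSP}{HSP}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Shift}{Shift}
\DeclareMathOperator{\Span}{span}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{acmplain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim*}{Claim}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
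\theoremstyle{acmdefinition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem*{question*}{Question}
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}
\numberwithin{equation}{section}

\begin{document}
\title{The Hidden Subgroup Problem for Nilpotent Groups and Solvable Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hidden Subgroup Problem (HSP) has a polynomial-time quantum solution for
abelian groups and, since 2007, for nilpotent groups of class 2. For class 3 and
higher it has remained open, even for $4\times 4$ unitriangular matrices over a
large prime field. We give a polynomial-time quantum algorithm for \emph{all}
finite nilpotent groups of any fixed class, with no restriction on the primes
involved or on the exponent. The algorithm uses the term operations $x\mapsto
x^t$ to convert an arbitrary hidden subgroup into a hidden kernel of affine type.
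We then classify the HSP over every solvable variety of groups. If the variety
contains none of the wreath products $\ZZ\wr\ZZ_p$, then its HSP is solvable in
quantum polynomial time. Otherwise its HSP is at least as hard as the dihedral
HSP.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}
Many of the super-polynomial speedups known in quantum computation come from
detecting a symmetry. The algorithms of Simon~\cite{Simon} and Shor~\cite{Shor}
are of this kind, and the problem that they have in common is the \emph{Hidden
Subgroup Problem}. Say that a function $f$ on a finite group $G$ \emph{hides} a
subgroup $H$ when the fibers of $f$ are the left cosets of $H$.
\begin{center} \begin{tabular}{rl}
  \multicolumn{2}{l}{\textbf{Hidden Subgroup Problem (HSP)}} \\ \midrule
  \texttt{Input:} & finite group $G$, \\
                  & oracle $f$ hiding some $H\leq G$ \\[0.25em]
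  \texttt{Task:}  & find generators of $H$
\end{tabular} \end{center}
The aim is a running time polynomial in the length of the encoding of $G$, which
is typically $O(\lg|G|)$ per generator. Kitaev~\cite{Kitaev} achieved this for
abelian groups. For dihedral groups the problem is tied to lattice
problems~\cite{Regev}, and the best established algorithms are
subexponential~\cite{Kuperberg}. Dihedral $2$-groups are nilpotent of unbounded
class, so the natural next case after the abelian groups is that of nilpotent
groups of \emph{bounded} class.

Ivanyos, Sanselme, and Santha~\cite{ISS} solved the case of class $2$ in 2007,
and supplied a reduction intended for use in higher classes. Their algorithm
depends on certain scaling automorphisms, which groups of higher class need not
have. Imran and Ivanyos~\cite{II} point out this obstacle, and handle bounded
class when the prime factors of $|G|$ are bounded as well. Other known cases are
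the solvable groups whose commutator subgroup has bounded exponent and derived
length~\cite{FIMSS} (see also~\cite{ELS}), some special extensions such as
$\ZZ_p^m\rtimes\ZZ_p$ of bounded class~\cite{BCvD, DHIS, IS}, and the families
in~\cite{Morales}. These results do not cover the unitriangular group
$U_4(\FF_p)$, which has order $p^6$ and class $3$. Poquillon~\cite{Poquillon}
has recently studied why existing methods fail for it, and the best running time
that we know to have been reported is $\tilde{O}(\sqrt{p})$
\cite[Section~10.20.6]{Senge}, which is exponential in the input size.

We prove that for every fixed $c$, the HSP for nilpotent groups of class at most
$c$ is solvable in quantum polynomial time. This turns out to be the one missing
case in a general classification. Given any set of group identities which implies
solvability, we show that the HSP for the finite groups satisfying them either has
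a polynomial-time quantum solution or is at least as hard as the dihedral HSP, and
we give an algebraic criterion which says which alternative applies.

Our classification is modeled on the work of Moore and Walenczyk~\cite{MW} on the \emph{Hidden
Kernel Problem}, where the hidden object is a congruence of an algebra. They use
the term operations of an algebra to bring its congruences into the affine case,
where Simon's circuit applies, and they obtain a classification by treating the
extreme members of a lattice of clones. They work with powers of 2-element
algebras, and for groups their problem concerns only normal subgroups. We use term
operations to bring \emph{non-normal} subgroups into the affine case, and we
replace the lattice of clones by the lattice of varieties. From~\cite{ISS, II} we
take the idea of canceling central characters across many copies of a state and
then descending to a smaller group. The main new step is to perform this
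cancellation in a subgroup of a power of $G$ which always has the scaling maps
that $G$ lacks.

Section~\ref{sec:background} collects the background in group theory and quantum
computation. Section~\ref{sec:kernels} restates the HSP in terms of states and
sets up its conversion to a hidden kernel. The algorithm for nilpotent groups is
in Section~\ref{sec:nilpotent}, and Section~\ref{sec:varieties} gives the
algorithms and reductions for solvable varieties. Section~\ref{sec:concl} states
the resulting classification and some open questions.

\section{Background} \label{sec:background}
This section fixes notation and states the results that we use without proof.
General references are~\cite{Robinson} for groups, \cite{Neumann} for varieties,
and~\cite{NC} for quantum computation.

\subsection{Groups and Varieties}
Commutators are left-normed, and the \emph{lower central series} of $G$ is given
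by $\gamma_1(G)=G$ and $\gamma_{d+1}(G)=[\gamma_d(G),G]$. The group is
\emph{nilpotent of class at most $c$} if $\gamma_{c+1}(G)=1$. Modulo
$\gamma_{d+1}(G)$, the commutator $[g_1,\dots,g_d]$ is multiplicative in each
argument, and $\gamma_d(G)$ is generated by those commutators whose entries come
from a given generating set of $G$. A finite nilpotent group is the direct product
of its Sylow subgroups.

If $G$ is a finite $p$-group, then its \emph{Frattini subgroup} is
$\Phi=G^p\gamma_2(G)$. By the Burnside basis theorem, any irredundant generating
set $x_1,\dots,x_r$ of $G$ maps to a basis of $G/\Phi\cong\ZZ_p^r$, and a subgroup
$H$ with $H\Phi=G$ is equal to $G$.

\begin{prop}[Magnus, see {\cite[Chapter~5]{MKS}}] \label{prop:magnus}
Let $F$ be the free group on $z_1,\dots,z_k$, and map it to the ring of integer
power series in noncommuting variables $Z_1,\dots,Z_k$ by $z_i\mapsto 1+Z_i$. An
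element of $F$ lies in $\gamma_d(F)$ if and only if every nonconstant monomial in
its image has degree at least $d$.
\end{prop}

A \emph{variety} is a class of groups defined by identities. It is closed under
subgroups, quotients, and arbitrary direct products. A variety is \emph{solvable}
if its members have bounded derived length.

For an abelian group $A$ and a prime $p$, the \emph{wreath product} $A\wr\ZZ_p$ is
the semidirect product of $p$ copies of $A$, indexed by $\ZZ_p$, with a group
$\gen{\sigma}$ of order $p$, where $\sigma$ moves coordinate $j$ to coordinate
$j+1$.

\subsection{Quantum Computation} \label{subsec:quantum}
We use black-box groups with unique encoding: elements are bit strings of a fixed
length, an oracle performs the group operations, and the group is given by
generators. Matrix groups and permutation groups are examples. The length of the
input is denoted by $\ell$, so $\lg|G|\leq\ell$. An algorithm is \emph{efficient}
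if it succeeds with probability at least $1-1/\tau$ in time polynomial in $\ell$
and $\lg\tau$, with each oracle call counted as one step.

\begin{prop}[Watrous~\cite{Watrous}] \label{prop:watrous}
There are efficient quantum algorithms which, given a solvable black-box group,
compute its order and prepare the uniform superposition of its elements to within
trace distance $1/\tau$.
\end{prop}

In intermediate steps we also allow quotients $\Gamma/N$ of solvable black-box
groups, given by generators of $\Gamma$ and $N$, with elements of $\Gamma$ serving
as \emph{names} for their cosets. By comparing orders of subgroups we can test
membership, compute normal closures, and make generating sets irredundant in such
a group. If it is nilpotent, then factoring its order~\cite{Shor} and taking
powers of the generators gives its Sylow subgroups.

Let $\omega_q=e^{2\pi i/q}$. The Fourier transform over $\ZZ_q$ can be implemented
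with exponentially small error~\cite{Kitaev}, and we treat it as exact. Suppose
that $U$ is a unitary with $U^q=I$. Put a control register in the uniform
superposition of all $s\in\ZZ_q$, apply $U^s$ to the target, apply the inverse
Fourier transform to the control, and measure the control. On outcome $y$ this
version of Simon's circuit applies to the target the projection
\begin{equation} \label{eq:projection}
  \frac1q\sum_{s\in\ZZ_q}\omega_q^{-ys}U^s
\end{equation}
onto the $\omega_q^y$-eigenspace of $U$. We call this \emph{measuring $U$}.

\subsection{Diagonal Equations}
The classical part of our algorithm rests on the following result.

\begin{prop}[Ivanyos, Santha~\cite{IS}] \label{prop:IS}
Fix $d\geq2$. Given a prime $p$ and vectors $y_1,\dots,y_S\in\FF_p^m$ with
$S>d^{d^2\log d}(m+1)^{d\log d}$, one can find a nonzero $b\in\FF_p^S$ with
$\sum_j b_j^dy_j=0$ in time polynomial in $S$ and $\lg p$.
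\end{prop}

For $d=1$, Gaussian elimination does the same with $S=m+1$. For fixed $c$ there is
therefore an integer-valued polynomial $S(m)$, independent of $p$, such that
$S(m)$ vectors suffice for every $d\leq c$.

\section{From Hidden Subgroups to Hidden Kernels} \label{sec:kernels}
A subgroup $H$ of a $p$-group need not be the kernel of any homomorphism, but
$H\Phi$ is the kernel of a homomorphism onto a vector space. Our goal is to turn
access to $H$ into access to $H\Phi$. The result of this conversion will be a
quantum state, so we first put the problem in a form which allows for that.

\subsection{The Stabilizer Problem}
An \emph{action} of $G$ is a unitary representation $R$ of $G$ on a subspace $\HH$
of the state space of some register, together with an oracle for
$\ket{g}\otimes\phi\mapsto\ket{g}\otimes R(g)\phi$ and its inverse, where $g$ is a
name and $\phi\in\HH$. A unit vector $\psi\in\HH$ \emph{hides} the subgroup $H$ if
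\[
  \ip{\psi}{R(g)\psi}
  = \begin{cases} 1 & \text{if } g\in H, \\ 0 & \text{otherwise.} \end{cases}
\]
In this case $R(g)\psi$ depends only on $gH$, and distinct cosets give orthogonal
vectors. The following formulation is from~\cite{FIMSS}.
\begin{center} \begin{tabular}{rl}
  \multicolumn{2}{l}{\textbf{The Stabilizer Problem (Stab)}} \\ \midrule
  \texttt{Input:} & finite group $G$ with an action $R$, \\
                  & copies of a state $\psi$ hiding some $H\leq G$ \\[0.25em]
  \texttt{Task:}  & find generators of $H$
\end{tabular} \end{center}
The width of the register counts toward $\ell$, and taking a copy of $\psi$ counts
as one step.

\begin{obs} \label{obs:hsp_to_stab}
For solvable black-box groups $G$, an efficient solution of $\Stab(G)$ gives an
efficient solution of $\HSP(G)$.
\end{obs}

Indeed, by Proposition~\ref{prop:watrous} one query prepares
$\psi=|G|^{-1/2}\sum_x\ket{x}\ket{f(x)}$. Let $R(g)$ send $\ket{x}$ to
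$\ket{xg^{-1}}$ in the first register. Then $\ip{\psi}{R(g)\psi}$ is the fraction
of $x$ for which $f(xg^{-1})=f(x)$, so $\psi$ and $f$ hide the same subgroup.
Every coset state $|H|^{-1/2}\sum_{h\in H}\ket{xh}$ also hides $H$ under this
action.

\subsection{Power Sequences and Packets} \label{subsec:packets}
Let $G$ be a $p$-group of order $q=p^n>1$ and class at most $c$, with Frattini
subgroup $\Phi$, and let $\psi$ hide $H\leq G$. The unary term operations of $G$
are the maps $g\mapsto g^t$. They preserve every subgroup, but usually are not
homomorphisms. They do give rise to homomorphisms if we record all of them at
once.

\begin{defn} \label{defn:sequences}
Let $G^{\ZZ}$ be the group of functions $\ZZ\to G$ under pointwise multiplication.
For $g\in G$ define $\hat g\in G^{\ZZ}$ by $\hat g(t)=g^t$, and let
\[
  P=\gen{\hat g\mid g\in G},
  \qquad
  \hat H=\gen{\hat h\mid h\in H}.
\]
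Define $P_1=\{u\in P\mid u(1)\in\Phi\}$, and $P_d=\gamma_d(P)$ for $d\geq2$. For
$b\in\ZZ$, the \emph{dilation} $\delta_b$ is given by $(\delta_bu)(t)=u(bt)$.
\end{defn}

The members of $P$ are polynomial sequences in the sense of Lazard and
Leibman~\cite{Lazard, Leibman}, although we will not need that theory. The
following observation is what replaces the automorphisms of~\cite{ISS}.

\begin{obs} \label{obs:dilation}
Each $\delta_b$ is an endomorphism of $G^{\ZZ}$, and $\delta_b\hat g=\hat g^{\,b}$
for all $g\in G$. Hence $\delta_b$ maps each of $P$, $\hat H$, and $P_d$ (for
$d\geq2$) into itself.
\end{obs}

As a subgroup of a power of $G$, the group $P$ has exponent dividing $q$ and
satisfies $P_{c+1}=1$. Each $u\in P$ is periodic with period $q$. For
$a=(a_1,\dots,a_k)\in\ZZ_q^k$ we can thus define a representation of $P$ on
$\HH^{\otimes k}$ by
\[
  R_a(u)=R\big(u(a_1)\big)\otimes\dots\otimes R\big(u(a_k)\big).
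\]
Scaling the vector $a$ has the same effect as a dilation,
\begin{equation} \label{eq:scaling}
  R_{ba}(u)=R_a(\delta_bu).
\end{equation}
Finally, let $\EE=\Span\{R(g)\psi\mid g\in\Phi\}$. The objects handled by the
algorithm are the following.

\begin{defn} \label{defn:packet}
For $1\leq d\leq c+1$, a \emph{packet of depth $d$} is a pair $(a,\xi)$,
consisting of a classically known vector $a\in\ZZ_q^k$ and a state
$\xi\in\HH^{\otimes k}$ for some $k$, such that
\begin{enumerate}[label=(P\arabic*)]
  \item some $a_j$ is not divisible by $p$,
  \item $\xi\in\EE^{\otimes k}$, and
  \item $R_a(u)\xi=\xi$ for all $u\in\hat H\cup P_d$.
\end{enumerate}
\end{defn}

Since $u(1)\in H$ for every $u\in\hat H$, the pair $((1),\psi)$ is a packet of
depth $c+1$. We will show that polynomially many packets of depth $d+1$ yield one
of depth $d$, and that a packet of depth $1$ hides the kernel $H\Phi$.

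\section{The HSP and Nilpotent Groups: Algorithms} \label{sec:nilpotent}
The main result of this section is Theorem~\ref{thm:nilpotent}. Its corollary is
immediate, because $k\times k$ unitriangular matrices form a group of class $k-1$.

\begin{thm} \label{thm:nilpotent}
Fix $c\geq1$. There are efficient quantum algorithms for $\HSP(G)$ and $\Stab(G)$,
where $G$ ranges over all finite nilpotent groups of class at most $c$.
\end{thm}

\begin{cor} \label{cor:unitriangular}
Fix $k$. For every finite field $\FF$, the HSP for $U_k(\FF)$ is solvable in
quantum time polynomial in $\lg|\FF|$.
\end{cor}

We keep the notation of Section~\ref{subsec:packets} and fix an irredundant
generating set $x_1,\dots,x_r$ of $G$, so $r\leq n$. The proof takes five lemmas.
The first two describe $P$, the third solves diagonal equations modulo $q$, and the
last two concern packets. The word used in the first lemma is a standard
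construction, going back to Higman (see~\cite[Chapter~3]{Neumann}).

\begin{lem} \label{lem:generators}
Let $X$ be the set of products $x_{i_1}\cdots x_{i_k}$ with $1\leq k\leq c$. Then
$\{\hat x\mid x\in X\}$ generates $P$.
\end{lem}
\begin{proof}
Let $F$ be the free group on $z_1,\dots,z_{c+1}$. For $T\subseteq[c+1]$, let
$\pi_T$ be the endomorphism of $F$ which sends $z_i$ to $1$ for $i\in T$ and fixes
the other generators, and write $\pi_i=\pi_{\{i\}}$. Define maps $F\to F$ by
\[
  \Delta_iw=w\,\pi_i(w)^{-1},
  \qquad
  \Delta=\Delta_{c+1}\circ\dots\circ\Delta_1.
\]
Each $\pi_j$ commutes with each $\Delta_i$, and $\pi_i\Delta_iw=1=\Delta_i1$. It
follows that $\pi_i\Delta w=1$ for all $i$ and $w$. On power series $\pi_i$ is the
substitution $Z_i\mapsto0$, so every nonconstant monomial in the image of $\Delta
w$ contains all $c+1$ variables. By Proposition~\ref{prop:magnus}, $\Delta
w\in\gamma_{c+1}(F)$.

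Expanding the definition, $\Delta w$ is a product of factors $\pi_T(w)^{\pm1}$, one
for each $T\subseteq[c+1]$. The first factor is $w$, and the order and signs of the
factors do not depend on $w$. Take $w=(z_1\cdots z_{c+1})^t$ and substitute
elements $g_1,\dots,g_{c+1}\in G$. Since $\gamma_{c+1}(G)=1$, we obtain
\[
  (g_1\cdots g_{c+1})^t
  \prod_{T\neq\emptyset}\Big(\prod_{i\notin T}g_i\Big)^{\pm t}=1,
\]
with the same order and signs for every $t\in\ZZ$. The power sequence of
$g_1\cdots g_{c+1}$ therefore lies in the group generated by the power sequences
of its proper subproducts.

Since $G$ is finite, every $g\in G$ is a positive word in the $x_i$. If the word
has length greater than $c$, cut it into $c+1$ nonempty pieces. Every proper
subproduct of the pieces is a shorter word, so the lemma follows by induction on
length.
\end{proof}

Let $Y_1$ be the list of the sequences
\[
  \hat x_i^{\,p}
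  \qquad\text{and}\qquad
  \widehat{x_{i_1}\cdots x_{i_k}}\,\big(\hat x_{i_1}\cdots\hat x_{i_k}\big)^{-1}
  \quad(2\leq k\leq c),
\]
and for $2\leq d\leq c$ let $Y_d$ be the list of commutators $[\hat
g_1,\dots,\hat g_d]$ with $g_1,\dots,g_d\in X$. Each list has at most
$m=(r+1)^{c^2}$ members, and each member can be evaluated at any $t\in\ZZ_q$ in
polynomial time by repeated squaring.

\begin{lem} \label{lem:layers}
Let $1\leq d\leq c$.
\begin{enumerate}
  \item For $u\in P$ we have $u(t)\Phi=u(1)^t\Phi$. In particular, the members of
    $P_1$ take all of their values in $\Phi$.
  \item $P_{d+1}\leq P_d$, and $P_d/P_{d+1}$ is central in $P/P_{d+1}$.
  \item $P_d$ is generated by $Y_d\cup P_{d+1}$.
  \item $\delta_bu\in u^{b^d}P_{d+1}$ for all $u\in Y_d$ and $b\in\ZZ$.
\end{enumerate}
\end{lem}
\begin{proof}
The equation in item~1 holds for each $\hat g$, and it passes to products because
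$G/\Phi$ is abelian. The map $u\mapsto u(1)\Phi$ induces an isomorphism
$P/P_1\cong G/\Phi$, so $P_2\leq P_1$. Item~2 now follows from the definition of
the lower central series.

For $d\geq2$, item~3 follows from Lemma~\ref{lem:generators}. For $d=1$, let $N$
be generated by $Y_1\cup P_2$. This is a normal subgroup of $P$ contained in $P_1$.
By Lemma~\ref{lem:generators} and the choice of $Y_1$, the abelian group $P/N$ is
generated by the images of $\hat x_1,\dots,\hat x_r$, each of order dividing $p$.
Thus $|P/N|\leq p^r=|P/P_1|$, and $N=P_1$.

On the abelian group $P/P_2$, the dilation $\delta_b$ and the $b$-th power map are
endomorphisms which agree on the generators $\hat g$. This proves item~4 for $d=1$.
For $d\geq2$ we have, modulo $P_{d+1}$,
\[
  \delta_b[\hat g_1,\dots,\hat g_d]
  =[\hat g_1^{\,b},\dots,\hat g_d^{\,b}]
  \equiv[\hat g_1,\dots,\hat g_d]^{b^d}. \qedhere
\]
\end{proof}

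Next we extend Proposition~\ref{prop:IS} from $\ZZ_p$ to $\ZZ_q$. Applying it once
for each of the $n$ powers of $p$ would need exponentially many vectors, so we
apply it to a bounded number of them and finish with Hensel's lemma. Put
\[
  \nu=2\lfloor\lg c\rfloor+1,
  \qquad S=S(m),
  \qquad M=(mn+1)S^{\nu}.
\]

\begin{lem} \label{lem:diagonal}
Let $1\leq d\leq c$. Given $y_1,\dots,y_M\in\ZZ_q^m$, one can find integers
$b_1,\dots,b_M$, not all divisible by $p$, with $\sum_jb_j^dy_j=0$, in time
polynomial in $m$ and $\lg q$.
\end{lem}
\begin{proof}
For $J\subseteq[M]$ let $A_J=\gen{y_j\mid j\in J}$. Every subgroup of $\ZZ_q^m$ is
generated by $m$ elements, so each $p^iA_J/p^{i+1}A_J$ is an $\FF_p$-space of
dimension at most $m$. All the linear algebra needed in these groups can be done in
polynomial time with the Smith normal form. A \emph{good sum} on a nonempty set $I$
is an expression $\sum_{j\in I}b_j^dy_j$ in which no $b_j$ is divisible by $p$.

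\begin{claim*}
Let $i\leq\nu$. Given $S^i$ indices from $J$, we can find a good sum on some subset
of them whose value lies in $p^iA_J$.
\end{claim*}
\begin{claimproof}
For $i=0$ take the single vector $y_j$. Given $S^{i+1}$ indices, split them into
$S$ blocks of size $S^i$, and find good sums $w_1,\dots,w_S\in p^iA_J$ within the
blocks. Proposition~\ref{prop:IS}, applied in $p^iA_J/p^{i+1}A_J$, gives
$\beta_k\in\{0,\dots,p-1\}$, not all zero, with $\sum_k\beta_k^dw_k\in
p^{i+1}A_J$. After dropping the terms with $\beta_k=0$, this is a good sum.
\end{claimproof}

Start with $J=[M]$ and proceed in rounds. In each round, use the claim to find good
sums with values in $p^\nu A_J$ on disjoint subsets of $J$, until fewer than
$S^\nu$ indices of $J$ are unused. Let $I$ be the set of used indices. The total of
these sums is a good sum on $I$ with value in $p^\nu A_J$. If $A_I=A_J$ then stop,
and otherwise replace $J$ by $I$.

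Each replacement makes $A_J$ strictly smaller, so there are at most $mn$ of them.
Each loses fewer than $S^\nu$ indices, so every round starts with $|J|\geq S^\nu$
and produces a nonempty $I$. When we stop, we can compute integers $\mu_j$ such
that
\[
  \sum_{j\in I}b_j^dy_j=p^\nu\sum_{j\in I}\mu_jy_j,
  \qquad p\nmid b_j\text{ for all }j\in I.
\]

For $j\in I$ consider $f_j(z)=z^d-(b_j^d-p^\nu\mu_j)$. Writing $v_p$ for the
$p$-adic valuation, we have
\[
  v_p\big(f_j(b_j)\big)\geq\nu>2v_p(d)=2v_p\big(f_j'(b_j)\big).
\]
By Hensel's lemma $f_j$ has a $p$-adic root $b_j'\equiv b_j\pmod p$, and Newton
iteration computes it modulo $q$ in polynomial time. Then $\sum_{j\in
I}(b_j')^dy_j=0$, and we set $b_j'=0$ for $j\notin I$.
\end{proof}

\begin{lem} \label{lem:combine}
Let $1\leq d\leq c$. From $M$ packets of depth $d+1$, held in separate registers,
we can produce a packet of depth $d$ in time polynomial in $\ell$ and the total
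number of registers.
\end{lem}
\begin{proof}
For each given packet $(a,\xi)$, measure $R_a(u)$ for each $u\in Y_d$ in turn. To
apply $R_a(u)^s$ we compute names for the elements $u(a_j)^s$, call the action on
each register, and uncompute the names. Let $y(u)\in\ZZ_q$ be the outcomes and let
$\xi'$ be the final state.

\begin{claim*}
The pair $(a,\xi')$ is a packet of depth $d+1$, and
$R_a(u)\xi'=\omega_q^{y(u)}\xi'$ for all $u\in Y_d$.
\end{claim*}
\begin{claimproof}
Let $\mathfrak F$ be the space of vectors fixed by $R_a(P_{d+1})$. It contains
$\xi$, and it is invariant under $R_a(P)$ because $P_{d+1}$ is normal. By
Lemma~\ref{lem:layers}(2), the operators $R_a(u)$ with $u\in P_d$ commute on
$\mathfrak F$ with all of $R_a(P)$. The projections~\eqref{eq:projection} are
linear combinations of these operators. They therefore preserve $\mathfrak F$, and
on $\mathfrak F$ they commute with one another and with $R_a(\hat H)$. This proves
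(P3) and the eigenvalue equations.

By Lemma~\ref{lem:layers}(1), each $R_a(u)$ with $u\in P_d$ is a tensor product of
operators from $R(\Phi)$. These preserve $\EE$, so (P2) persists. The vector $a$ is
unchanged, so (P1) holds.
\end{claimproof}

We now have packets $(a^{(j)},\xi_j)$ of depth $d+1$ with outcome vectors
$y_j=(y_j(u))_{u\in Y_d}$, for $j\in[M]$. Pad these vectors with zeros to length
$m$, let $b_1,\dots,b_M$ be given by Lemma~\ref{lem:diagonal}, and define
\[
  a=\big(b_1a^{(1)},\dots,b_Ma^{(M)}\big),
  \qquad
  \xi=\xi_1\otimes\dots\otimes\xi_M.
\]
Some $b_j$ is prime to $p$, and so is some entry of the corresponding $a^{(j)}$.
Thus (P1) holds, and (P2) is clear. By~\eqref{eq:scaling},
\[
  R_a(u)\xi=\bigotimes_{j=1}^M R_{a^{(j)}}(\delta_{b_j}u)\,\xi_j
  \qquad\text{for all }u\in P.
\]
If $u\in\hat H\cup P_{d+1}$, then $\delta_{b_j}u\in\hat H\cup P_{d+1}$ by
Observation~\ref{obs:dilation}, so $R_a(u)\xi=\xi$. If $u\in Y_d$, then
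Lemma~\ref{lem:layers}(4) gives
\[
  R_a(u)\xi
  =\bigotimes_{j=1}^M R_{a^{(j)}}(u)^{b_j^d}\,\xi_j
  =\omega_q^{\sum_jb_j^dy_j(u)}\xi
  =\xi.
\]
By Lemma~\ref{lem:layers}(3), $\xi$ is fixed by all of $P_d$. Hence $(a,\xi)$ is a
packet of depth $d$.
\end{proof}

Identify $P/P_1\cong G/\Phi$ with $\ZZ_p^r$ using the basis $x_1,\dots,x_r$, and
let $K\leq\ZZ_p^r$ be the subspace $H\Phi/\Phi$. Write $K^\perp$ for its orthogonal
complement under the dot product. The next lemma shows that a packet of depth $1$
is an instance of Simon's problem for $K$.

\begin{lem} \label{lem:sample}
From a packet $(a,\xi)$ of depth $1$ we can obtain a uniformly random element of
$K^\perp$, in time polynomial in $\ell$ and the number of registers.
\end{lem}
\begin{proof}
On the space of vectors fixed by $R_a(P_1)$, the representation $R_a$ induces a
representation $v\mapsto U_v$ of $P/P_1=\ZZ_p^r$. We first show that $\xi$ hides
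$K$. Let $u\in P$ represent $v$. If $v\in K$, then $u\in\hat hP_1$ for some $h\in
H$, and $U_v\xi=\xi$ by (P3).

Suppose that $v\notin K$, and use (P1) to choose $j$ with $p\nmid a_j$. By
Lemma~\ref{lem:layers}(1), the image of $u(a_j)$ in $\ZZ_p^r$ is $a_jv\notin K$, so
$u(a_j)\notin H\Phi$. For all $g,g'\in\Phi$ we then have $g^{-1}u(a_j)g'\notin H$,
which means that
\[
  \ip{R(g)\psi}{R(u(a_j))R(g')\psi}=0.
\]
Thus $R(u(a_j))\EE$ is orthogonal to $\EE$, and (P2) gives $\ip{\xi}{U_v\xi}=0$.

Now measure $R_a(\hat x_1),\dots,R_a(\hat x_r)$ using the Fourier transform over
$\ZZ_p$. On the space in question these operators commute and have order dividing
$p$. By~\eqref{eq:projection}, the outcome $y\in\ZZ_p^r$ has probability
\[
  \frac1{p^r}\sum_{v\in\ZZ_p^r}\omega_p^{-y\cdot v}\ip{\xi}{U_v\xi}
  =\frac1{p^r}\sum_{v\in K}\omega_p^{-y\cdot v}.
\]
This is $1/|K^\perp|$ if $y\in K^\perp$, and $0$ otherwise.
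\end{proof}

It remains to assemble the lemmas.

\begin{customthm}{\ref{thm:nilpotent}}[redux]
Fix $c\geq1$. There are efficient quantum algorithms for $\HSP(G)$ and $\Stab(G)$,
where $G$ ranges over all finite nilpotent groups of class at most $c$.
\end{customthm}
\begin{proof}
By Observation~\ref{obs:hsp_to_stab} it is enough to solve $\Stab(G)$. If the
action is restricted to a subgroup $L$, then $\psi$ hides $H\cap L$. Since $H$ is
the product of its intersections with the Sylow subgroups of $G$, we may assume
that $|G|=p^n>1$.

Compute an irredundant generating set $x_1,\dots,x_r$ and the lists $Y_d$. Take
$M^c$ copies of $\psi$, regarded as packets of depth $c+1$, and apply
Lemma~\ref{lem:combine} to batches of $M$ packets for $d=c,c-1,\dots,1$. This gives
one packet of depth $1$, and Lemma~\ref{lem:sample} turns it into a uniform sample
from $K^\perp$. As $c$ is fixed and $r\leq n$, the number $M^c$ is bounded by a
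polynomial in $n$, so each sample takes polynomial time.

Draw $r+k$ independent samples. The space $K^\perp$ has at most $p^r$ hyperplanes,
so the samples fail to span it with probability at most $p^rp^{-(r+k)}\leq2^{-k}$.
When they span, linear algebra gives $K$. The subgroup $\Phi$ is the normal closure
of the elements $x_i^p$ and $[x_i,x_j]$, so we obtain generators of $H\Phi$.

If $K=\ZZ_p^r$, then $H\Phi=G$ and hence $H=G$. Otherwise $H\Phi$ is a proper
subgroup of $G$ which contains $H$ and has class at most $c$. In that case we
replace $G$ by $H\Phi$ and repeat, stopping if the group becomes trivial. There are
at most $n$ passes. Choosing $k$ and the accuracy of the subroutines so that each
has failure probability $1/(\tau\ell^{C})$, for a sufficiently large constant $C$,
completes the proof.
\end{proof}

For a group of order $p^n$, the number of copies of $\psi$ needed is bounded in
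terms of $n$, $c$, and $\tau$ alone. In particular, $U_4(\FF_p)$ needs only $O(1)$
queries for bounded error. The degree of the polynomial running time grows with
$c$, and we have not tried to optimize it.

\section{The HSP and Solvable Varieties: Algorithms and Hardness}
\label{sec:varieties}
For a variety $\cl V$, write $\HSP(\cl V)$ and $\Stab(\cl V)$ for the problems in
which $G$ ranges over the finite members of $\cl V$. Algorithms pass down the
lattice of varieties and hardness passes up. We will locate the boundary between
the two among solvable varieties.

The standard of hardness is the \emph{abelian hidden shift problem}. Here we are
given $A=\ZZ_{n_1}\times\dots\times\ZZ_{n_k}$ and oracles for injective functions
$f_0,f_1$ on $A$ with $f_1(x)=f_0(x+s)$, and we must find $s$. Its cyclic case is
equivalent to the dihedral HSP under quantum polynomial-time
reductions~\cite{EH}. The version for states is as follows.
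\begin{center} \begin{tabular}{rl}
  \multicolumn{2}{l}{\textbf{The Shift Problem (Shift)}} \\ \midrule
  \texttt{Input:} & $A=\ZZ_{n_1}\times\dots\times\ZZ_{n_k}$ with an action $R$, \\
                  & copies of a state $\psi$ hiding $\{0\}$, \\
                  & copies of $R(s)\psi$ for some $s\in A$ \\[0.25em]
  \texttt{Task:}  & find $s$
\end{tabular} \end{center}
The two main results of this section are stated next and illustrated in
Figure~\ref{fig:lattice}.

\begin{thm} \label{thm:tractable}
Let $\cl V$ be a solvable variety which contains $\ZZ\wr\ZZ_p$ for no prime $p$.
Then $\HSP(\cl V)$ and $\Stab(\cl V)$ have efficient quantum algorithms.
\end{thm}

\begin{thm} \label{thm:hard}
Let $\cl V$ be a solvable variety which contains $\ZZ\wr\ZZ_p$ for some prime $p$.
\begin{enumerate}
  \item The abelian hidden shift problem, and hence the dihedral HSP, reduces to
    $\HSP(\cl V)$ in quantum polynomial time.
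  \item $\Stab(\cl V)$ has an efficient quantum algorithm if and only if $\Shift$
    has one for all finite abelian groups.
\end{enumerate}
\end{thm}

\begin{figure} \centering
\begin{tikzpicture}[font=\scriptsize,
    v/.style={draw, circle, inner sep=0.17em},
    new/.style={v, very thick}, hard/.style={v, fill=black!50}]
  \node[v, label=below:$\cl N_1$] (N1) at (0,0) {};
  \node[v, label=left:$\cl N_2$] (N2) at (-1.6,0.7) {};
  \node[new, label=left:$\cl N_3$] (N3) at (-1.6,1.5) {};
  \node[new, label=left:$\cl N_c$] (Nc) at (-1.6,2.4) {};
  \node[new, label=left:$\cl T$] (T) at (-1.6,3.2) {};
  \node[hard, label=left:$\cl W_2$] (W2) at (0.5,1.2) {};
  \node[hard, label=right:$\cl W_3$] (W3) at (1.3,1.2) {};
  \node[hard, label=right:{$\cl W_5\ \cdots$}] (W5) at (2.5,1.2) {};
  \node[hard, label=right:$\cl S_2$] (S2) at (1.3,2.5) {};
  \node[hard, label=above:$\cl S_\lambda$] (S) at (0,4) {};
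  \draw (N1) -- (N2);
  \draw[very thick] (N2) -- (N3) (Nc) -- (T);
  \draw[very thick, dotted] (N3) -- (Nc);
  \draw[black!40] (N1) -- (W2) -- (S2) (N1) -- (W3) -- (S2)
    (N1) -- (W5) -- (S2) (N3) -- (S2) (T) -- (S);
  \draw[dotted] (S2) -- (S);
\end{tikzpicture}
\caption{Part of the lattice of solvable varieties, for $\lambda\geq c>3$. Here
  $\cl N_c$ and $\cl S_\lambda$ are the groups of class at most $c$ and of derived
  length at most $\lambda$, $\cl T$ consists of the $G\in\cl S_\lambda$ with
  $\gamma_{c+1}(G)$ of exponent dividing a fixed $e$, and $\cl W_p$ is generated by
  $\ZZ\wr\ZZ_p$. Plain nodes were known to be tractable, bold nodes are shown to be
  tractable here, and shaded nodes are at least as hard as the dihedral HSP.}
\Description{See caption.}
\label{fig:lattice}
\end{figure}

Both theorems rest on two reductions. The first encodes a shift as a subgroup of a
wreath product, a familiar device when $p=2$.

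\begin{lem} \label{lem:wreath}
Fix a prime $p$. For finite abelian $A$, the problem $\Shift(A)$ reduces to
$\Stab(A\wr\ZZ_p)$, and the hidden shift problem for $A$ reduces to
$\HSP(A\wr\ZZ_p)$, both in polynomial time.
\end{lem}
\begin{proof}
Let $W=A\wr\ZZ_p$, let $z=(s,0,\dots,0)$, and let $H=z\gen{\sigma}z^{-1}$. This
subgroup has order $p$, and its only element of the form $a\sigma$ with $a\in A^p$
is $(s,-s,0,\dots,0)\sigma$. It therefore determines $s$, and we need only hide it.

For $\Shift$, let $W$ act on $\HH^{\otimes p}$, with $A^p$ acting coordinatewise and
$\sigma$ permuting the factors cyclically. The state $\psi^{\otimes p}$ hides
$\gen{\sigma}$. Its translate by $z$ is $R(s)\psi\otimes\psi^{\otimes(p-1)}$, which
hides $H$.

For the oracle problem, define $F(a\sigma^i)$ to be the $p$-tuple whose $j$-th
entry is $f_1(a_j)$ if $j=i$ and $f_0(a_j)$ otherwise. This is the result of
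applying the injection $f_0$ to each coordinate of $a+\sigma^i(z)$. The formula
$(a\sigma^i)\cdot v=a+\sigma^i(v)$ defines a permutation action of $W$ on $A^p$ in
which $z$ has stabilizer $H$. Thus $F$ hides $H$.
\end{proof}

The second reduction is the orbit superposition method of Friedl, Ivanyos, Magniez,
Santha, and Sen~\cite{FIMSS}. We include a proof of the form that we need.

\begin{lem} \label{lem:lift}
Consider a class of pairs $(G,A)$, where $G$ is solvable and $A$ is an abelian
normal subgroup given by generators. If $\Stab$ is efficiently solvable for the
groups $G/A$, and $\Shift$ is efficiently solvable for the quotients of the groups
$A$, then $\Stab$ is efficiently solvable for the groups $G$.
\end{lem}
\begin{proof}
Let $\psi$ hide $H\leq G$. The $k$ generators of $A$ define a surjection
$\pi:\ZZ_{|A|}^k\to A$, and under $R\circ\pi$ the state $\psi$ hides
$\pi^{-1}(A\cap H)$. Find this subgroup using Theorem~\ref{thm:nilpotent} with
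$c=1$. This gives generators of $A\cap H$, and the Smith normal form expresses
$\bar A=A/(A\cap H)$ as an explicit product of cyclic groups. The group $\bar A$
acts on the span of $R(A)\psi$, and for this action $\psi$ hides the trivial
subgroup.

Let $U$ be a circuit, with measurements deferred, which solves $\Shift(\bar A)$
with failure probability at most $\eta$ from $t\geq1$ copies of each input state.
Define
\[
  \Psi=|\bar A|^{-1/2}\sum_{v\in\bar A}\big(R(v)\psi\big)^{\otimes t}.
\]
The vectors $(R(x)\psi)^{\otimes t}$, one for each coset $xH$, are orthonormal, and
$R(g)^{\otimes t}\Psi$ is their normalized sum over the cosets contained in $gAH$.
It follows that $G/A$ acts on the span of the translates of $\Psi$, and that $\Psi$
hides $AH/A$.

To prepare $\Psi$, use $2t$ copies of $\psi$ to form
\[
  |\bar A|^{-1/2}\sum_{v\in\bar A}
    \ket{v}\otimes\big(R(v)\psi\big)^{\otimes t}\otimes\psi^{\otimes t}.
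\]
Apply $U$ to the last $2t$ registers and fresh ancillas, subtract its answer from
the first register, and apply $U^{-1}$. For each $v$ this resets $\ket{v}$ to
$\ket{0}$ and restores everything else, up to an error of norm at most
$2\sqrt\eta$. The result is within $2\sqrt{|G|\eta}$ of
$\ket{0}\otimes\Psi\otimes\psi^{\otimes t}$. Both $t$ and the number of copies of
$\Psi$ used by the algorithm for $G/A$ are polynomial in $\ell$, $\lg\tau$, and
$\lg(1/\eta)$. Taking $\lg(1/\eta)=C(\ell+\lg\tau)$ for a large constant $C$
therefore makes the accumulated error less than $1/(4\tau)$.

We thus obtain elements $g_i\in AH$ which generate $AH$ modulo $A$. For each $i$
there is a unique $v\in\bar A$ with $R(g_i)\psi=R(v)\psi$. Find it using $\Shift$,
and let $a_i\in A$ represent it, so that $a_i^{-1}g_i\in H$. The subgroup $H_0\leq
H$ generated by $A\cap H$ and the elements $a_i^{-1}g_i$ satisfies $AH_0=AH$ and
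$A\cap H_0=A\cap H$. Hence $H_0=H$.
\end{proof}

We also need the structure of the varieties which omit the wreath products.
Dichotomies of this kind are due to Groves~\cite{Groves}, and we claim no novelty
for the next statement. A direct proof is given for completeness.

\begin{prop} \label{prop:structure}
Let $\cl V$ be a solvable variety which contains $\ZZ\wr\ZZ_p$ for no prime $p$.
There are $c,e\geq1$ such that $\gamma_{c+1}(G)$ has exponent dividing $e$ for
every $G\in\cl V$.
\end{prop}
\begin{proof}
Let $\lambda$ bound the derived length in $\cl V$. A \emph{pair} will mean a group
$G\in\cl V$ together with an abelian normal subgroup $A$, which we write additively
and regard as a $\ZZ[G]$-module under conjugation.

\begin{claim*}
There are $m_0,k\geq1$ such that $m_0(g-1)^kA=0$ for every pair $(G,A)$ and every
$g\in G$.
\end{claim*}
\begin{claimproof}
Let $I$ be the ideal of those $f\in\ZZ[x]$ such that $f(g)A=0$ for all pairs and
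all $g$, and let $\Omega$ be the set of nonzero complex numbers at which all of $I$
vanishes. If $f(x)\in I$ then $f(x^j)\in I$ for $j\geq1$, so $\Omega$ is closed
under positive powers.

Suppose that $\Omega$ contains a root of unity of prime order $p$. Then it contains
all $p$-th roots of unity, so $I\subseteq(x^p-1)\ZZ[x]$. Taking a direct product of
one witness for each $f\notin I$, we find a pair $(G,A)$ and elements $g\in G$,
$a\in A$ such that $f(g)a=0$ exactly when $f\in I$. Let $A_0$ be generated by the
elements $g^i\cdot a$ for $i\in\ZZ$. The rule $g^i\cdot a\mapsto x^i$ defines a
surjection $A_0\to\ZZ[x]/(x^p-1)$. Also, if $g^j=1$ with $j>0$, then $x^j-1\in I$
and so $p\mid j$. The external semidirect product $A_0\rtimes\gen{g}$ therefore maps
onto
\[
  \ZZ[x]/(x^p-1)\rtimes\ZZ_p\cong\ZZ\wr\ZZ_p.
\]
But it embeds in $G\times G$ by $(b,g^i)\mapsto(bg^i,g^i)$, so $\ZZ\wr\ZZ_p\in\cl
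V$, a contradiction.

It follows that $I\neq0$, so $\Omega$ is finite. Being closed under powers, it
consists of roots of unity, and as none has prime order, $\Omega\subseteq\{1\}$.
Thus $I\QQ[x]$ is generated by some $x^j(x-1)^k$, and a positive integer multiple
of this polynomial lies in $I$. Since $g$ acts invertibly, the claim follows.
\end{claimproof}

\begin{claim*}
Let a $\QQ$-algebra be spanned by a group $F$ of units of derived length at most
$j$, with $(g-1)^k=0$ for all $g\in F$. Then every product of $k^j$ factors of the
form $g-1$ with $g\in F$ is zero.
\end{claim*}
\begin{claimproof}
This is trivial for $j=0$. For $j\geq1$, choose an abelian normal subgroup $B$ such
that $F/B$ has derived length at most $j-1$. In the commutative algebra spanned by
$B$, the finite series $\log b$ is defined and satisfies $\log(bb')=\log b+\log b'$.
Each of $\log b$ and $b-1$ is a multiple of the other, so $(\log b)^k=0$. For
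$b_1,\dots,b_k\in B$, polarization gives
\[
  k!\prod_{i=1}^k\log b_i
  =\sum_{T\subseteq[k]}(-1)^{k-|T|}\Big(\log\prod_{i\in T}b_i\Big)^k=0,
\]
and hence $\prod_i(b_i-1)=0$. Since $B$ is normal, the ideal $J$ generated by the
elements $b-1$ satisfies $J^k=0$. By induction in the quotient by $J$, every
product of $k^{j-1}$ factors lies in $J$.
\end{claimproof}

Let $s=k^\lambda$, and let $F$ be the free solvable group of derived length
$\lambda$ on $z_1,\dots,z_s$. By the second claim, $\prod_i(z_i-1)$ lies in the
ideal of $\QQ[F]$ generated by the elements $(g-1)^k$. Clearing denominators, some
positive multiple $m_1\prod_i(z_i-1)$ lies in the ideal of $\ZZ[F]$ generated by
the elements $m_0(g-1)^k$. By the first claim,
\[
  m_1(g_1-1)\cdots(g_s-1)A=0
\]
for every pair $(G,A)$ and all $g_1,\dots,g_s\in G$.

In a series of normal subgroups of $G$, call a factor \emph{small} if it is abelian
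of exponent dividing $m_1$. For every pair, the series $A\geq[A,G]\geq
[A,G,G]\geq\cdots$ reaches a small subgroup after $s$ central factors. Applying
this to the factors of the derived series, every $G\in\cl V$ has a series of normal
subgroups with $\lambda s$ central factors and $\lambda$ small ones.

We finish by moving the central factors to the top. Suppose that a small factor
$T/Z$ lies directly above a central factor $Z/Y$, and work modulo $Y$. For $x,y\in
T$ the commutator $[x,y]$ is central, so $[x,y]^{m_1}=[x^{m_1},y]=1$. Hence $[T,T]$
is small. Modulo $[T,T]$ we likewise have $[x,g]^{m_1}=[x^{m_1},g]=1$ for $x\in T$
and $g\in G$. The series
\[
  T\geq[T,G]Y\geq[T,T]Y\geq Y
\]
thus consists of a central factor above two small ones. Use this exchange to move
each central factor, starting with the highest, above all the small factors. Each
central factor at most doubles the number of small ones. We conclude that the
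proposition holds with $c=\lambda s$ and $e=m_1^{\lambda2^c}$.
\end{proof}

We can now prove the two theorems stated at the start of the section.

\begin{customthm}{\ref{thm:tractable}}[redux]
Let $\cl V$ be a solvable variety which contains $\ZZ\wr\ZZ_p$ for no prime $p$.
Then $\HSP(\cl V)$ and $\Stab(\cl V)$ have efficient quantum algorithms.
\end{customthm}
\begin{proof}
If $A$ is an elementary abelian $p$-group, then $(\sigma-1)^p=\sigma^p-1=0$ on
$A^p$, so $A\wr\ZZ_p$ has class at most $p$. For fixed $p$, Lemma~\ref{lem:wreath}
and Theorem~\ref{thm:nilpotent} therefore solve $\Shift(A)$ efficiently (this case
was first solved in~\cite{FIMSS}).

Let $\lambda$ bound the derived length in $\cl V$, and take $c$ and $e$ from
Proposition~\ref{prop:structure}. Form the list $p_1,\dots,p_k$ by writing down the
prime factors of $e$, with multiplicity, $\lambda$ times over. For finite $G\in\cl
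V$ define
\[
  N_0=\gamma_{c+1}(G),
  \qquad
  N_i=[N_{i-1},N_{i-1}]\,\gen{x^{p_i}\mid x\in N_{i-1}}.
\]
These are normal subgroups of $G$, and each can be computed as the normal closure
of commutators and powers of known generators. Since $N_0$ has exponent dividing
$e$, each pass through the prime factors of $e$ takes a subgroup into its
commutator subgroup. Hence $N_k=1$.

Theorem~\ref{thm:nilpotent} solves $\Stab(G/N_0)$. Each $N_{i-1}/N_i$ is an
elementary abelian $p_i$-group, so Lemma~\ref{lem:lift} takes us from $G/N_{i-1}$
to $G/N_i$. The number of steps depends only on $\cl V$, so the resulting algorithm
for $\Stab(G)$ is efficient. Observation~\ref{obs:hsp_to_stab} gives the statement
for the HSP.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
If $A$ is abelian with $k$ generators, then $A\wr\ZZ_p$ is a quotient of
$\ZZ^k\wr\ZZ_p$, which embeds in $(\ZZ\wr\ZZ_p)^k$. Thus $A\wr\ZZ_p\in\cl V$, and
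Lemma~\ref{lem:wreath} proves item~1 and the forward implication of item~2. For the
converse, apply Lemma~\ref{lem:lift} to each of the boundedly many factors of the
derived series of $G$.
\end{proof}

The algorithms extend to the \emph{state hidden subgroup problem} of Bouland,
Giurgic\u{a}-Tiron, and Wright~\cite{BGW} by the known technique of amplifying
orthogonality with tensor powers. For nilpotent groups, this removes the bound on
the exponent of the commutator subgroup required by Epperly, Lee, and
Surti~\cite{ELS}.

\begin{cor} \label{cor:state}
Let $\cl V$ be as in Theorem~\ref{thm:tractable}, for example the variety of groups
of class at most $c$. Suppose that we are given $\epsilon>0$, a finite $G\in\cl V$
with an action $R$, and copies of a state $\phi$ which is fixed by $H\leq G$ and
satisfies $|\ip{\phi}{R(g)\phi}|\leq1-\epsilon$ for $g\notin H$. Then $H$ can be
found with probability $1-1/\tau$ in time polynomial in $\ell$, $1/\epsilon$, and
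$\lg\tau$.
\end{cor}
\begin{proof}
Define a $G$-equivariant map $V:\CC[G/H]\to\HH^{\otimes t}$ by
$V\ket{gH}=(R(g)\phi)^{\otimes t}$, and let $\eta=|G|(1-\epsilon)^t$. Then
$\|V^\dagger V-I\|\leq\eta$. If $\eta<1$, the map $W=V(V^\dagger V)^{-1/2}$ is an
equivariant isometry, and
\[
  \|W-V\|=\|I-(V^\dagger V)^{1/2}\|\leq\eta.
\]
Thus $\phi^{\otimes t}$ is within $\eta$ of the state $W\ket{H}$, which hides $H$.
Run the algorithm for $\Stab(\cl V)$ on copies of $\phi^{\otimes t}$, with
$t=\lceil C(\ell+\lg(\tau/\epsilon))/\epsilon\rceil$ for a large constant $C$.
\end{proof}

\section{Conclusion} \label{sec:concl}
Theorems~\ref{thm:nilpotent}, \ref{thm:tractable}, and~\ref{thm:hard} together
account for every solvable variety of groups.

\begin{thm} \label{thm:classification}
Let $\cl V$ be a solvable variety of groups.
\begin{enumerate}
  \item If $\ZZ\wr\ZZ_p\notin\cl V$ for every prime $p$, then $\HSP(\cl V)$ is
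    solvable in quantum polynomial time. This includes every nilpotent variety.
  \item If $\ZZ\wr\ZZ_p\in\cl V$ for some prime $p$, then the dihedral HSP reduces
    to $\HSP(\cl V)$ in quantum polynomial time.
\end{enumerate}
\end{thm}

Item~1 is unconditional. Item~2 is a reduction, and it cannot be strengthened to a
super-polynomial query lower bound, since polynomially many quantum queries suffice
for every finite group~\cite{EHK}. It does show that no further solvable variety
can be added to item~1 without solving the dihedral HSP.

A running time polynomial in both $\ell$ and $c$ would solve the HSP for dihedral
$2$-groups. A weaker improvement of Theorem~\ref{thm:nilpotent} may be more
accessible.

\begin{question*}
Can the HSP for nilpotent groups of class $c$ be solved in quantum time
$F(c)\,\ell^{O(1)}$ for some function $F$, with an exponent independent of $c$?
\end{question*}

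Solvability was used both in Proposition~\ref{prop:structure} and to bound the
number of applications of Lemma~\ref{lem:lift}. Varieties of finite exponent
contain none of the groups $\ZZ\wr\ZZ_p$, and our methods say nothing about the
powers of the alternating group $A_5$.

\begin{question*}
Does item~1 of Theorem~\ref{thm:classification} hold for varieties which are not
solvable? In particular, is $\HSP(A_5^n)$ solvable in quantum time polynomial in
$n$?
\end{question*}

\end{document}
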